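\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Subexponential torsion growth]{Subexponential torsion growth in finite covers of every closed hyperbolic three--manifold}
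\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed orientable hyperbolic three--manifold has a tower of finite covers, with injectivity radius tending to infinity, along which the homology torsion, the regulator and the Ray--Singer torsion are all subexponential in the volume. The growth rate predicted by $L^2$--torsion is $1/6\pi$. In particular, a conjecture of Brock and Dunfield fails over every such manifold.
\end{abstract}

\maketitle

\section{Introduction}

The Reidemeister torsion of a finite abelian cover is a product of twisted torsions of the base, one for each character of the covering group. J.~Porti~\cite{Porti} used this to compute orders of homology groups, and J.~Dubois and Y.~Yamaguchi~\cite{DY} established it for twisted Alexander polynomials. Formulas of this kind explain why the growth of homology torsion in abelian covers is governed by a Mahler measure~\cite{SW,Le14}.

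For covers of a hyperbolic three--manifold which approach the universal cover, the Mahler measure should be replaced by the $L^2$--torsion. Let $Y$ be a closed connected orientable hyperbolic three--manifold. Write $\tau(Y)$ for the logarithm of its Ray--Singer torsion and $\reg(Y)$ for the covolume of $H^1(Y;\ZZ)$ in the space of harmonic forms. The Cheeger--M\"uller theorem gives (see~\cite[Section~1]{BD})
\begin{equation}\label{eq:CM}
\tau(Y)=\log|\Tor H_1(Y;\ZZ)|-\log\vol(Y)+2\log\reg(Y).
\end{equation}
N.~Bergeron and A.~Venkatesh~\cite{BV} conjectured that $\log|\Tor H_1|/\vol$ tends to $1/6\pi$ in congruence towers whose injectivity radius tends to infinity. T.~L\^e~\cite{Le18} and W.~L\"uck~\cite{Lueck} made related conjectures without arithmetic hypotheses, and L\^e proved that $1/6\pi$ is an upper bound. J.~Brock and N.~Dunfield~\cite[Conjecture~1.13]{BD} conjectured that $\tau/\vol$ tends to $1/6\pi$ for all covers of a fixed closed manifold which Benjamini--Schramm converge to $\mathbb H^3$.

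We show that over \emph{every} closed hyperbolic three--manifold there are towers with no exponential growth at all.

\begin{maintheorem*}
Let $M$ be a closed connected orientable hyperbolic three--manifold. There is a tower $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ of connected finite covers, whose injectivity radii tend to infinity, such that
\[
\lim_{j\to\infty}\frac{\log|\Tor H_1(M_j;\ZZ)|}{\vol(M_j)}
=\lim_{j\to\infty}\frac{\log\reg(M_j)}{\vol(M_j)}
=\lim_{j\to\infty}\frac{\tau(M_j)}{\vol(M_j)}=0 .
\]
\end{maintheorem*}

So the conjecture of Brock and Dunfield holds for no $M$, and there is no closed arithmetic $M$ for which the congruence hypothesis of Bergeron and Venkatesh can be omitted. The missing torsion is not absorbed by the regulator, a possibility studied in~\cite{BSV}. We do not claim that our covers are regular, and the theorem says nothing about congruence towers.

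Three earlier results are close to ours. Brock and Dunfield~\cite{BD} constructed integer homology spheres which Benjamini--Schramm converge to $\mathbb H^3$; these are not covers of a fixed manifold. Q.~Guo~\cite{Guo} found cofinal towers of link complements, which have torsion--free homology, over the cusped manifolds associated with ideal right--angled polyhedra; he uses reflections and does not assert Benjamini--Schramm convergence. H.~Kammeyer~\cite{Kam}, building on work of J.~Boschheidgen, disproved determinant approximation for the Heisenberg group.

The idea in~\cite{BD} is to cancel a high power of a surface homeomorphism against its inverse. Inside covers of a general $M$ we have no cheap way to run a monodromy backwards, and we proceed in three steps instead. First we find, in a finite cover, a quasi--Fuchsian surface $S$ whose complement is a product except for one solid torus. Next we show that, along copies of a quasi--Fuchsian surface, finite covers can imitate in homology any Dehn surgery on a class whose components add up to zero (Theorem~\ref{thm:realize}). Finally we perturb the homological monodromy so that it has no eigenvalue on the unit circle. A direct sum of copies of it then preserves two complementary rational Lagrangians, and with these as boundary conditions its growth cancels exactly.

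The use of Kahn--Markovic surfaces to prescribe homology in finite covers goes back to H.~Sun~\cite{Sun} and Y.~Liu and V.~Markovic~\cite{LM}. The first step is inspired by the work of L.~Mosher~\cite{Mosher} and Liu~\cite{Liu} on the boundary of a fibered cone. The last one is related to J.~Levine's theorem~\cite{Levine} that a knot whose Alexander polynomial has no root on the unit circle has finite algebraic concordance order.

\section*{Organization}

Section~\ref{sec:prelim} collects facts on lattices, Kleinian groups and symplectic maps. Section~\ref{sec:pieces} defines the pieces from which our covers are assembled. Section~\ref{sec:realize} constructs pieces with prescribed homology, and Section~\ref{sec:almost} constructs the surface $S$. The Main Theorem is proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lattices and regulators}
We use two standard facts.
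\begin{itemize}
\item[(L1)] The torsion subgroup of the quotient of $\ZZ^d$ by nonzero vectors $x_1,\dots,x_r$ has order at most $\prod\|x_i\|$.
\item[(L2)] If a linear map $F$ of Euclidean spaces sends a full lattice $A$ to a discrete group, then $\covol(A\cap\ker F)\covol(FA)\le\max(1,\|F\|)^{\operatorname{rank}A}\covol(A)$. Every subgroup of $\ZZ^d$ has covolume at least $1$ in its span.
\end{itemize}

Let $Y$ be a finite simplicial complex, with $v(Y)$ vertices. Give $H^1(Y;\IR)$ the quotient of the $\ell^2$--norm on cocycles, and let $r(Y)$ be the covolume of $H^1(Y;\ZZ)$. If $Y$ runs over the finite covers of a fixed smoothly triangulated closed Riemannian manifold, then
\begin{equation}\label{eq:compare}
|\log\reg(Y)-\log r(Y)|\le C\,b_1(Y).
\end{equation}
Indeed, the Whitney map and the integration of harmonic forms over edges are bounded by local estimates, hence uniformly in $Y$ (compare~\cite{BSV}).

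\begin{lemma}\label{lem:reg}
If $Y$ is connected and $0<\eta\le1$, then
\[\log r(Y)\ge-\eta\,v(Y)-b_1(Y)\log(2/\eta).\]
\end{lemma}

\begin{proof}
Put $v=v(Y)$ and $b=b_1(Y)$. We have $r(Y)=\covol(Z^1)/\covol(B^1)$, where $Z^1$ and $B^1$ are the integral cocycles and coboundaries. By Kirchhoff's theorem, $\covol(B^1)^2$ is the number of spanning trees. By the Cauchy--Binet formula, $\covol(Z^1)^2$ is at least the number of sets of $v-1+b$ edges on which no nonzero cocycle vanishes. Each spanning tree lies in such a set, and each such set contains at most $\binom{v+b}{b}$ spanning trees. Hence $r(Y)^{-2}\le\binom{v+b}b\le(1+\eta)^{v+b}\eta^{-b}$.
\end{proof}

\subsection{Kleinian groups}
Let $G$ be the fundamental group of a closed orientable hyperbolic three--manifold. The limit set of a subgroup $\Gamma$ is $\Lim\Gamma\subset S^2$, and its complement is $\Omega(\Gamma)$. We rely on the following theorems; see~\cite{AFW} for a survey of the first two.
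\begin{itemize}
\item[(H1)] (Tameness and the covering theorem.) A finitely generated subgroup of $G$ is quasiconvex, or else it is virtually the group of a virtual fiber. In the second case its limit set is $S^2$.
\item[(H2)] (\cite{Agol,HW}.) The manifold virtually fibers. Every finitely generated subgroup is separable, and every quasiconvex subgroup is a retract of a subgroup of finite index.
\item[(H3)] (\cite{KM}, in the form of~\cite[Theorem~1.1]{CF}.) Any two disjoint closed round discs in $S^2$ are separated by the limit set of a closed quasi--Fuchsian surface subgroup of $G$.
\item[(H4)] (\cite{GMRS}; \cite{Gitik,BC} together with (H2).) If $A$ and $B$ are quasiconvex, then so is $A\cap B$, and $\Lim(A\cap B)=\Lim A\cap\Lim B$. There are finite index subgroups $A'\subset A$ and $B'\subset B$ containing $A\cap B$ such that $\gen{A',B'}=A'*_{A\cap B}B'$ and this group is quasiconvex.
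\end{itemize}

Say that a subgroup is \emph{confined} to a neighbourhood $U$ of its limit set if its nontrivial elements send $S^2\setminus U$ into $U$. By proper discontinuity and residual finiteness, some subgroup of finite index is always confined to $U$.

\begin{lemma}\label{lem:thin}
In {\rm(H4)}, the limit set of $\gen{A',B'}$ can be made to lie in any given neighbourhood of $\Lim A\cup\Lim B$.
\end{lemma}

\begin{proof}
Put $J=A\cap B$ and fix $A',B'$ as in (H4). Choose decreasing sequences of finite index subgroups $A_i\subset A'$ and $B_i\subset B'$, each with intersection $J$. Let $x\in\gen{A_i,B_i}\setminus J$, and let $a\in(A_i\cup B_i)\setminus J$ be the first syllable of its normal form. In a Cayley graph of $A'*_JB'$ with generators in $A'\cup B'$, every path from $1$ to $x$ meets $aJ$. Fix $o\in\mathbb H^3$. By quasiconvexity, the geodesic from $o$ to $xo$ passes within a distance independent of $i$ of the set $((A_i\cup B_i)\setminus J)\,o$. As $i\to\infty$ these sets leave every compact subset of $\mathbb H^3$, and they accumulate only on $\Lim A\cup\Lim B$. The lemma follows.
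\end{proof}

\subsection{Symplectic maps}
Let $(E,\omega)$ be a symplectic vector space over $\Q$.

\begin{lemma}\label{lem:hyperbolic}
For each $T\in\Sp(E)$ there is $\Phi\in\Sp(E)$ such that, for infinitely many $k>0$, the map $\Phi T^k$ has no eigenvalue of modulus one.
\end{lemma}

\begin{proof}
In symplectic coordinates $(x,y)$, write $T^k=P_k\diag(D_k,D_k^{-1})Q_k$, where $P_k,Q_k$ are real orthogonal symplectic matrices and $D_k$ is diagonal with entries at least $1$. Along a subsequence, $P_k\to P$ and $Q_k\to Q$.

Consider the Hermitian form $|x|^2-|y|^2$. The matrix $\diag(D_k,D_k^{-1})$ does not decrease it. The matrix $\diag(2,\frac12)$ strictly increases it on nonzero complex vectors, and this is an open condition. Rational points are dense in the symplectic group, so we may choose $\Phi$ with $Q\Phi P$ close to $\diag(2,\frac12)$. For large $k$ in the subsequence, $Q_k\Phi T^kQ_k^{-1}$ strictly increases the form, which excludes an eigenvalue of modulus one.
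\end{proof}

\begin{lemma}\label{lem:witt}
Suppose that $\Theta\in\Sp(E)$ has no eigenvalue of modulus one. For some $m$ there are complementary Lagrangians $L_+,L_-\subset E^m$, invariant under the diagonal action of $\Theta$, with $\det(\Theta|L_\pm)=1$.
\end{lemma}

\begin{proof}
The adjoint for $\omega$ is an involution $*$ of the commutative algebra $\Q[\Theta]$, with $\Theta^*=\Theta^{-1}$. Let $p$ be the characteristic polynomial of $\Theta$. The Fourier series of $1/p$ on the unit circle converges absolutely. So there is $h\in\Q[t^{\pm1}]$ such that $1-hp=\sum e_jt^j$ satisfies $\sum|e_j|\le\frac12$. Since $\sum e_j\Theta^j=1$, we obtain, with $\sigma_j$ the sign of $e_j$,
\[
-1=\Big(1-2\sum|e_j|\Big)+\sum|e_j|\,(1-\sigma_j\Theta^j)(1-\sigma_j\Theta^j)^* .
\]
A nonnegative rational number is a sum of squares. Hence $-1=\sum_{i=1}^sa_ia_i^*$ with $a_i\in\Q[\Theta]$. Define matrices over $\Q[\Theta]$ by
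\[
A_0=(0),\qquad A_i=\begin{pmatrix}A_{i-1}&a_i\\ a_i^*&-A_{i-1}\end{pmatrix}.
\]
By induction, $A=A_s$ satisfies $A^*=A$ and $A^2=-1$. Take $m=2^{s+1}$ and $L_\pm=\{(x,\pm Ax)\mid x\in E^{2^s}\}$. These are complementary Lagrangians, and each is isomorphic to $E^{2^s}$ as a $\Q[\Theta]$--module.
\end{proof}

\section{Definition of pieces and their relations}\label{sec:pieces}

In this section and the next, $X$ is a closed oriented hyperbolic three--manifold with group $G$, and $S\subset X$ is a connected oriented embedded quasi--Fuchsian surface. We put $H=H_1(S;\Q)$, and write $\omega$ for the intersection form on $H$ and on its powers.

\begin{definition}
A \emph{piece} is a compact three--manifold $P$, possibly disconnected, with an immersion $P\to X$ which maps each boundary component homeomorphically onto $S$. A boundary component is an \emph{input} if $P$ lies on its positive side, and an \emph{output} otherwise. If $P$ has $p$ inputs and $p$ outputs, its \emph{relation} is
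\[
\cL(P)=\{(a,a')\in H^p\oplus H^p\mid a\text{ and }a'\text{ are homologous in }P\},
\]
where $a$ lies on the inputs and $a'$ on the outputs. A subspace of this form is called \emph{realizable}.
\end{definition}

By duality, $\cL(P)$ is Lagrangian for $(-\omega)\oplus\omega$. Gluing an output to an input produces another piece. By the Mayer--Vietoris sequence, its relation is obtained by equating the two corresponding coordinates and then forgetting them. A piece without boundary is a finite cover of $X$.

\begin{example}
For $0\ne v\in H^p$ and $\kappa\in\Q$, consider the Lagrangian
\[
\cR(v,\kappa)=\{(a,a+sv)\mid a\in H^p,\ s\in\Q,\ \omega(a,v)+\kappa s=0\}.
\]
For $\kappa\neq0$ it is the graph of a transvection. We have $\cR(tv,t^2\kappa)=\cR(v,\kappa)$ for $t\in\Q^*$.
\end{example}

Suppose that a finite cover $Y$ is glued from pieces $P_i$ along copies $S_e$ of $S$. Put $A=\bigoplus_eH_1(S_e;\ZZ)$, and let $K_i\subset A$ consist of the differences $a-a'$ for the integral points $(a,a')$ of $\cL(P_i)$.

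\begin{lemma}\label{lem:glue}
We have
\[|\Tor H_1(Y;\ZZ)|\le\Big|\Tor\Big(A\big/\sum_i K_i\Big)\Big|\cdot\prod_i|\Tor H_1(P_i;\ZZ)|^2.\]
\end{lemma}

\begin{proof}
Use the exact sequence, with integer coefficients,
\[
\bigoplus_iH_2(P_i,\partial P_i)\to A\to H_1(Y)\to\bigoplus_iH_1(P_i,\partial P_i).
\]
The image of $H_2(P_i,\partial P_i)$ has index at most $|\Tor H_1(P_i)|$ in $K_i$. The torsion subgroup of $H_1(P_i,\partial P_i)\cong H^2(P_i)$ is isomorphic to $\Tor H_1(P_i)$.
\end{proof}

\section{Pieces with a prescribed relation}\label{sec:realize}

\subsection{Statement of the result}

\begin{theorem}\label{thm:realize}
Let $v=(v_1,\dots,v_p)\in H^p$ be nonzero, with $v_1+\dots+v_p=0$. Then $\cR(v,\kappa)$ is realizable for every $\kappa\in\Q$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:realize}}

The geometric step attaches a closed surface to a given subgroup along a given curve. It is essential that the given subgroup is not replaced by one of finite index.

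\begin{lemma}\label{lem:surface}
Let $\Gamma\subset G$ be quasiconvex, and let $c\in\Gamma\setminus\{1\}$ be represented by a simple closed curve in $\Omega(\Gamma)/\Gamma$. There is a closed orientable surface group $\pi_1(O)\subset G$, in which $c$ is represented by a nonseparating simple closed curve, such that $\gen{\Gamma,\pi_1(O)}=\Gamma*_{\gen c}\pi_1(O)$.
\end{lemma}

\begin{proof}
Let $c^\pm$ be the fixed points of $c$. Let $U\subset\Omega(\Gamma)$ be the $c$--invariant lift of a thin open annulus around the curve, and put $Z=S^2\setminus(U\cup\{c^\pm\})$. In the torus $(S^2\setminus\{c^\pm\})/\gen c$, the images of $U$ and $Z$ are complementary annuli whose cores represent $c$. So $Z$ is connected and $Z/\gen c$ is compact. Each element of $\Gamma\setminus\gen c$ sends $U$ into $Z$.

Choose a chain of small closed round discs $B_j\subset U$, $j\in\ZZ$, with $cB_j=B_{j+r}$ for some even $r$. We require that the boundaries of consecutive discs cross, and that all other pairs of discs are disjoint. Enlarge them slightly and equivariantly to open discs $U_j$ whose closures have the same properties. By (H3) there are closed surface groups $\Delta_j$, with $\Delta_{j+r}=c\Delta_jc^{-1}$, whose limit circles run around thin annuli about $\partial B_j$. Consecutive limit circles meet. We may assume that $\Delta_j$ is confined to $U_j$.

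Let $A$ be generated by $c$ and the $\Delta_j$ with $j$ odd, and $B$ by $c$ and the $\Delta_j$ with $j$ even. Consider the open set $Z'=S^2\setminus(\{c^\pm\}\cup\bigcup\overline{U_j})$, which contains $Z$. By ping--pong, each element of $A\setminus\gen c$ or $B\setminus\gen c$ sends $Z'$ into $\bigcup U_j$. Thus $\Lim A$ and $\Lim B$ miss $Z$, and $A$ and $B$ are quasiconvex by (H1).

Apply Lemma~\ref{lem:thin}, taking as neighbourhood the complement of a compact fundamental set for $\gen c$ in $Z$. Since $c\in A\cap B$, we obtain finite index subgroups $\Delta_j'\subset\Delta_j$, permuted by $c$, such that the limit set of
\[
\Lambda=\gen{c,\ \Delta'_j\ (j\in\ZZ)}
\]
misses $Z$. The group $\Lambda$ is finitely generated, hence quasiconvex.

It is also freely indecomposable. Indeed, let it act on a tree with trivial edge stabilizers. Each $\Delta_j'$ fixes a unique vertex. By (H4) the group $\Delta_j'\cap\Delta_{j+1}'$ is infinite, so all these vertices coincide, and $c$ fixes this vertex too. Therefore the compact manifold $(\mathbb H^3\cup\Omega(\Lambda))/\Lambda$ has incompressible boundary. The component of $\Omega(\Lambda)$ containing $Z$ is thus stabilized by a closed surface group $\pi_1(O)$, which contains $c$.

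The elements $y\in\pi_1(O)$ with $yZ\cap Z\ne\emptyset$ form finitely many double cosets of $\gen c$. By separability we can pass to a finite cover of $O$, whose group still contains $c$, so that each element of $\pi_1(O)\setminus\gen c$ sends $Z$ into $U$. By~\cite{Scott} we may also make $c$ simple, and a further double cover makes it nonseparating. Ping--pong with $U$ and $Z$ now gives the amalgam.
\end{proof}

\begin{lemma}\label{lem:one}
For each nonzero $v\in H^p$ there is $\kappa$ such that $\cR((v,-v),\kappa)$ is realizable.
\end{lemma}

\begin{proof}
Take a small closed disc in $\Omega(\pi_1S)$ which is disjoint from its translates. Choose $p$ elements of $G$ which carry its complement into pairwise disjoint discs. By Klein's combination theorem~\cite{Maskit}, the corresponding conjugates of $\pi_1S$ generate their free product $\Gamma$, and one component of $\Omega(\Gamma)/\Gamma$ is a connected sum of $p$ copies of $S$. A nonzero multiple of $v\in H^p=H_1(\Gamma;\Q)$ is represented by a simple closed curve $c$ on this component.

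Apply Lemma~\ref{lem:surface}. Map $\Gamma*_{\gen c}\pi_1(O)$ to $\ZZ/2$, trivially on $\Gamma$ and by intersection number with $c$ on $\pi_1(O)$. The kernel $\Gamma'$ is the group of a double cover of $O$ with a copy of $\Gamma$ attached along each of the two lifts of $c$. These lifts are homologous and nonseparating. Hence the kernel of $H^p\oplus H^p\to H_1(\Gamma';\Q)$ is spanned by $w=(v,-v)$.

The group $\Gamma'$ contains a closed surface group of infinite index, so it is quasiconvex by (H1). By (H2) it is a retract of $\pi_1(Y)$ for some finite cover $Y$ of $X$. We obtain $2p$ lifts of $S$ to $Y$ such that the kernel of $H^{2p}\to H_1(Y;\Q)$ is $\Q w$. As this kernel is one--dimensional, the lifts are distinct, and therefore disjoint.

Cut $Y$ along them to get a piece $P$. By the Mayer--Vietoris sequence, the differences $a'-a$ with $(a,a')\in\cL(P)$ form exactly the line $\Q w$. Being Lagrangian, $\cL(P)$ contains the orthogonal of $\{(a,a')\mid a'-a\in\Q w\}$, which is $\{(a,a)\mid\omega(a,w)=0\}$. It also contains some $(a_0,a_0+w)$. So $\cL(P)=\cR(w,-\omega(a_0,w))$.
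\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Call the components of $v$ the \emph{legs} of $\cR(v,\kappa)$, and call $\kappa$ its \emph{framing}. We use two gluing operations, in situations where the resulting vector is nonzero.

\emph{Merging.} Glue the $i$th output to the $j$th input, where $i\neq j$. Substituting $a_j=a_i+sv_i$ shows that the legs $v_i,v_j$ are replaced by the single leg $v_i+v_j$, and that $\omega(v_i,v_j)$ is added to the framing.

\emph{Fusion.} Given pieces realizing $\cR((u,x),\kappa)$ and $\cR((u',-x),\kappa')$ with $0\ne x\in H$, glue the last output of each to the last input of the other. This forces their parameters $s$ to agree. The constraints become
\[
\omega(a,u)+\omega(b,x)+\kappa s=0,\qquad\omega(a',u')-\omega(b,x)+\kappa's=0,
\]
with $b\in H$ free. The result is $\cR((u,u'),\kappa+\kappa')$.

We first realize $\cR((x,-x),\kappa)$ for all $x\ne0$ and all $\kappa$. After rescaling $x$ we may assume that $\kappa$ is an even integer. Choose $y,z\in H$ with $\omega(y,z)=1$. Lemma~\ref{lem:one} gives a piece with the six legs $\pm x,\pm y,\pm z$ and some framing $\kappa_0$. Fuse $n$ copies of it in a row along the legs $\pm x$. We get framing $n\kappa_0$, legs $x$ and $-x$, and $n$ copies of each of $\pm y,\pm z$.

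Merge these last $4n$ legs in some order, and merge the resulting zero leg into $x$. The order describes a closed path in the square lattice, and twice its signed area is added to the framing. This area can be any integer between $-n^2$ and $n^2$. Taking $n$ large, with $n\kappa_0$ an even integer, we reach $\kappa$.

Now let $v$ be as in the theorem, and start from the piece of Lemma~\ref{lem:one}. Merge the legs $-v_1,\dots,-v_p$ into a zero leg, and merge this into $v_1$. We obtain $\cR(v,\kappa_1)$ for some $\kappa_1$. Choose $i$ with $v_i\ne0$. Fusion with $\cR((v_i,-v_i),\kappa-\kappa_1)$ gives $\cR(v,\kappa)$.
\end{proof}

\section{Surfaces which almost fiber}\label{sec:almost}

\subsection{Statement of the result}

\begin{proposition}\label{prop:almost}
Every closed orientable hyperbolic three--manifold has a finite cover $X_1$ with a connected nonseparating embedded quasi--Fuchsian surface $S_1$ and a class $\psi\in H^1(X_1;\ZZ)$ as follows. Let $N_1$ be $X_1$ cut along $S_1$. Relative to either of its boundary components, $N_1$ is homotopy equivalent to that component with one annulus attached along its two boundary circles. The class $\psi$ takes the value $1$ on the core of the annulus.
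\end{proposition}

\subsection{Proof of Proposition~\ref{prop:almost}}

By (H2) we may assume that the manifold fibers, with fiber $\Sigma$ and pseudo--Anosov monodromy of dilatation $\lambda$. Its group $G$ acts on $\widetilde\Sigma\times\IR$ and changes the height $t$ by integers. We use the singular Sol metric. It is quasi--isometric to $\mathbb H^3$, and the vertical flow has unit speed.

\begin{lemma}\label{lem:lyapunov}
There are a finite cover $X_1$, a nonsingular closed orbit $\gamma\subset X_1$ whose return map has positive eigenvalues, a class $\psi\in H^1(X_1;\ZZ)$ with $\psi(\gamma)=1$, and a continuous map $u\colon X_1\to\IR/\ZZ$ which is constant on $\gamma$ and strictly increasing along every other orbit.
\end{lemma}

\begin{proof}
Choose a nonsingular point $p\in\widetilde\Sigma$ and $g\in G$ which translates $\{p\}\times\IR$ upwards and preserves the four half--leaves at $p$. By (H3), choose a closed orientable quasi--Fuchsian group $\Delta$ whose limit circle separates the fixed points of $g$. Replace $g$ by a power, so that some neighbourhood of $\Lim\Delta$ has pairwise disjoint $\gen g$--translates. We may assume that $\Delta$ is confined to this neighbourhood. Then $\gen{g,\Delta}=\gen g*\Delta$. Let $\ell\in\ZZ_{>0}$ be the height of $g$.

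Take a properly embedded plane on which $\Delta$ acts cocompactly, and let $\cN$ be its closed $\ell$--neighbourhood. The signed distance to the plane gives a $\Delta$--invariant $\frac1{2\ell}$--Lipschitz function $\theta$ which, outside $\cN$, equals $1$ on the side of the attracting point of $g$ and $0$ on the other side.

\emph{Step 1: the cover with group $\gen g$.} Let $\gamma$ be the image of $\{p\}\times\IR$ in this cover. For a base point $x_0$, the locally finite sum
\[
u_0(x)=t(x)-\ell\sum_{j\in\ZZ}\big(\theta(g^{-j}x)-\theta(g^{-j}x_0)\big)
\]
is $g$--invariant. The set $\cN\cap g^j\cN$ is compact for $j\ne0$, and empty for large $|j|$. So, outside a compact subset of the cover, $u_0$ increases along the flow at rate at least $\frac12$. Multiply $u_0$ by a Lipschitz cutoff to get a function $u_1$ which vanishes on an open neighbourhood $W$ of $\gamma$. Choose a compact set $K_0\supset W$ outside which $u_1=u_0$ and the rate is at least $\frac12$.

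Let $a$ and $b$ be the distances from $p$ in $\widetilde\Sigma$ for the two transverse measures, labelled so that $\lambda^ta$ and $\lambda^{-t}b$ are $g$--invariant. They vanish simultaneously only at $p$. Hence
\[
h=\arctan(\lambda^ta-\lambda^{-t}b)
\]
vanishes on $\gamma$, and its derivative along the flow is continuous and positive elsewhere. Choose $R$ so large that $u_1+Rh$ increases at a positive rate on $K_0\setminus W$. Let $\chi\ge0$ be compactly supported, equal to $1$ near $K_0$, and with Lipschitz constant less than $1/\pi R$. Then $u_1+R\chi h$ is constant on $\gamma$ and strictly increasing along all other orbits. It has the form $u_0+\beta$, where $\beta$ has compact support.

\emph{Step 2: a finite cover.} Let $K\subset\widetilde\Sigma\times\IR$ be closed and $\gen g$--cocompact. We require its interior to contain $\{p\}\times\IR$, the lifted support of $\beta$, and all the sets $g^i\cN\cap g^j\cN$ with $i\ne j$. There is a finite index subgroup $\Delta'\subset\Delta$ such that, for $x\in\Lambda=\gen g*\Delta'$,
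\begin{align*}
xK\cap K\ne\emptyset&\ \Longrightarrow\ x\in\gen g,\\
x\cN\cap K\ne\emptyset&\ \Longrightarrow\ x\in\gen g\Delta',\\
x\cN\cap\cN\ne\emptyset&\ \Longrightarrow\ x\in\Delta'\gen g\Delta'.
\end{align*}
Indeed, in $\gen g*\Delta$ the conditions on the left define finitely many double cosets, of the forms $\gen gy\gen g$, $\gen gy\Delta$ and $\Delta y\Delta$ respectively. By normal forms, it suffices that $\Delta'$ contain none of the $\Delta$--syllables of their representatives $y$.

On the cover with group $\Lambda$, consider the map $\vartheta=\sum_{x\in\Lambda/\Delta'}\theta\circ x^{-1}$ to $\IR/\ZZ$. It vanishes outside a compact set and has degree one on $\gamma$. By the first implication $K/\gen g$ embeds in this cover, so we can put $u=t-\ell\vartheta+\beta$. By the second, $u$ agrees with $u_0+\beta$ on $K/\gen g$, up to a constant. By the third, near any other point at most one summand of $\vartheta$ is nonconstant, so there $u$ increases at rate at least $\frac12$.

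Since $\Lambda$ is separable, a compact neighbourhood of $K/\gen g$ and of the support of $\vartheta$ embeds in a finite cover $X_1$ (see~\cite{Scott}). Extend $\vartheta$ and $\beta$ by zero, and let $\psi$ be the class of $\vartheta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:almost}]
Let $S_1$ be a level set of $u$ which misses $\gamma$. It is nonempty, because there are other closed orbits. It is locally a graph over the fiber, so it is a closed surface, bicollared by the flow. Cut $X_1$ along it to get $N_1$, with incoming boundary $S_-$ and outgoing boundary $S_+$. On $N_1$ the function $u$ is real valued. Hence a half--orbit which stays in $N_1$ converges to $\gamma$.

Near $\gamma$ there are coordinates $(x,y,t)\in\IR^2\times\IR/\ell\ZZ$ in which the flow is $(\lambda^sx,\lambda^{-s}y,t+s)$. Consider the block $\{|x|,|y|\le\eta,\ |xy|\le\delta\}$, which is an octagon times a circle. Take $\eta$ small and then $\delta$ much smaller. Then $u<u(\gamma)$ on the two entry annuli and $u>u(\gamma)$ on the two exit annuli. So an orbit which leaves the block never returns to it in $N_1$.

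The union $V$ of the orbit segments in $N_1$ which meet the block is therefore a solid torus with core $\gamma$. It meets each of $S_\pm$ in two longitudinal annuli, and these alternate around $\partial V$. The closure of $N_1\setminus V$ is a product $F\times[0,1]$ of orbit segments, attached along the four intermediate annuli. This gives the asserted homotopy type relative to $S_-$ and to $S_+$. The components of $N_1$ which miss $V$ are products. After deleting parallel components of $S_1$, we may thus assume that $N_1$ is connected.

We claim that $F$ is connected. On its four oriented boundary circles, in cyclic order, $\psi$ takes the values $1,-1,1,-1$, and the sum over each component of $F$ is zero. If $F$ were disconnected, it would have two components, each containing two adjacent circles. Then exactly one of $S_\pm$ would be connected, although they are homeomorphic. This proves the claim, and shows that $S_1$ is connected.

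Finally, $\pi_1(N_1)$ is an HNN extension of each of $\pi_1(S_\pm)$ over an infinite cyclic group. So $S_1$ is incompressible and $N_1$ is not an interval bundle. By the Bonahon--Thurston dichotomy (see~\cite{AFW}), $S_1$ is quasi--Fuchsian.
\end{proof}

\subsection{Cyclic covers}\label{sec:cyclic}

The manifold $N_1$ is not a rational homology product, but it becomes one after twisting by any nontrivial character that factors through $\psi$. We exploit this by splitting the chains of a cyclic cover according to characters, as in~\cite{Porti,DY}.

Make $S_1$ smooth by an isotopy, and fix a smooth triangulation of $X_1$ in which it is a subcomplex. From now on $C$ denotes constants which depend only on this triangulation. For $q\ge2$, let $X$, $S$, $N$ be the covers of $X_1$, $S_1$, $N_1$ defined by $\psi$ modulo $q$. They are connected. Let $N^k$ and $N_1^k$ denote $k$ copies of $N$ and of $N_1$ glued end to end. The symbol $O(1)$ denotes quantities which may depend on $q$ but are bounded independently of $k$.

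The deck group gives an $\omega$--orthogonal splitting $H=H_1(S;\Q)=H^{\rm old}\oplus H^{\rm new}$, where $H^{\rm old}$ is the invariant part. For an automorphism $F$ of a rational vector space with a lattice $A$, put
\[
D(F)=[A:A\cap F^{-1}A].
\]
A change of lattice alters $\log D(F)$ by an amount bounded independently of $F$.

\begin{lemma}\label{lem:cyclic}
There is $T\in\Sp(H^{\rm new})$ such that $\cL(N^k)$ is the direct sum of the graph of $T^k$ and the transfer of $\cL(N_1^k)$. Moreover:
\begin{enumerate}
\item the inclusion of either end of $N^k$ is an isomorphism on the noninvariant part of rational homology;
\item $\log D(T^k)\le k\log q+O(1)$;
\item $\log|\Tor H_1(N^k;\ZZ)|\le Ck\log q+O(1)$;
\item $\cL(N_1^k)$ and $\cL(N^k)$ have bases of integral vectors for which the sum of the logarithms of the norms is at most $Ck+O(1)$ and $Cq^2k+O(1)$ respectively.
\end{enumerate}
\end{lemma}

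\begin{proof}
Let $\cO=\ZZ[z]/(1+z+\dots+z^{q-1})$, a local system on $X_1$ through $\psi$. The transfer gives an exact sequence
\begin{equation}\label{eq:transfer}
0\to C_*(N_1^k;\ZZ)\to C_*(N^k;\ZZ)\to C_*(N_1^k;\cO)\to0,
\end{equation}
whose last term is rationally the noninvariant part. By Proposition~\ref{prop:almost}, $H_*(N_1,S_\pm;\cO)$ is computed by the map $z-1\colon\cO\to\cO$ from degree $2$ to degree $1$. This map is injective with cokernel $\ZZ/q$. So $H_*(N_1^k,S_\pm;\cO)$ is concentrated in degree $1$ and has order $q^k$. Hence both maps $H_1(S_\pm;\cO)\to H_1(N_1^k;\cO)$ are injective, with images of index at most $q^k$.

This proves (1), defines $T$ and gives the splitting of $\cL(N^k)$. The map $T$ is symplectic since its graph is Lagrangian. Using the image of $H_1(S_1;\cO)$ as lattice, we get (2). We also get $\log|\Tor H_1(N_1^k;\cO)|\le k\log q+O(1)$. By (L1), $\log|\Tor H_1(N_1^k;\ZZ)|\le Ck$. The transfer is rationally injective on homology, so (3) follows from~\eqref{eq:transfer}.

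For (4), the manifold $N^k$ has at most $Cqk$ simplices. By Cramer's rule its relative $2$--cycles are spanned by integral ones of norm at most $e^{Cqk}$. Their boundaries span $\cL(N^k)$, which has dimension at most $Cq$. The argument for $N_1^k$ is the same.
\end{proof}

\section{Finite covers with small torsion}\label{sec:main}

\subsection{Statement of the result}

\begin{theorem}\label{thm:small}
Let $M$ be a closed connected orientable hyperbolic three--manifold and let $\epsilon>0$. There is a connected finite cover $Y$ of $M$ such that
\[
\log|\Tor H_1(Y;\ZZ)|+b_1(Y)+|\log\reg(Y)|\le\epsilon\vol(Y).
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:small}}

We keep the notation of Section~\ref{sec:cyclic} and use pieces over $(X,S)$. The integers $q$, $k$, $n$ will be taken large, in this order.

Put $\nu=q^2$, and let $B_k$ be the disjoint union of $\nu$ copies of $N^k$. Consider the symplectic subspace
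\[
E=\{(a_1,\dots,a_\nu)\in(H^{\rm new})^\nu\mid a_1+\dots+a_\nu=0\}\subset H^\nu .
\]
Its orthogonal $E^\perp$ is the sum of $(H^{\rm old})^\nu$ and the diagonal copy of $H^{\rm new}$. The map $T$ acts diagonally on $E$. The relation $\cL(B_k)$ is the direct sum of the graph of $T^k|E$ and a relation $\cL'_k$ on $E^\perp$.

Choose $\Phi\in\Sp(E)$ by Lemma~\ref{lem:hyperbolic}. Transvections generate $\Sp(E)$. So Theorem~\ref{thm:realize} provides a piece $P$ whose relation is the graph of $\Phi\oplus\mathrm{id}_{E^\perp}$. This piece does not depend on $k$.

Take $k$ such that $\Theta=\Phi T^k$ has no eigenvalue of modulus one, and let $m$ and $L_\pm\subset E^m$ be given by Lemma~\ref{lem:witt}. Compose the relations $\cR(v,0)$ as $v$ runs through a basis of $L_+$. The result is $L_+\times L_+$ on $E^m$ and the identity on $(E^\perp)^m$. Compose this with the analogous relation for $L_-$. By Theorem~\ref{thm:realize} we obtain a piece $W$ whose relation is $L_+\times L_-$ on $E^m$ and the identity on $(E^\perp)^m$.

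Now form the chain $B_k,P,B_k,P,\dots,B_k,P$ with $n$ copies of each piece. Take $m$ such chains. Glue their outputs to the inputs of $W$, and their inputs to the outputs of $W$. This gives a finite cover $Y_n$ of $X_1$, possibly disconnected, and counting sheets we find
\begin{equation}\label{eq:size}
v(Y_n)\ge mn\,q^3k .
\end{equation}
Below, $O(1)$ is independent of $k$, $m$ and $n$, while $O_k(1)$ is only independent of $n$.

\begin{lemma}\label{lem:tor}
Each copy of $E$ on the gluing surfaces maps to zero in $H_1(Y_n;\Q)$, and
\[
\log|\Tor H_1(Y_n;\ZZ)|\le mn\big(Cq^2k\log q+O(1)\big)+O_k(1).
\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:glue}. By Lemma~\ref{lem:cyclic}(3), the torsion of the pieces contributes within the stated bound.

The lattice $A$ is a sum of $m(2n+1)$ copies of $H_1(S;\ZZ)^\nu$. Let $A_0$ and $A'$ be its intersections with the sum of the copies of $E$ and of $E^\perp$ respectively. The index of $A_0\oplus A'$ in $A$ has logarithm $mn\,O(1)$. All the relations split along this decomposition. Moreover, replacing $\sum K_i$ by a subgroup of finite index can only increase the torsion of the quotient. So it suffices to estimate the quotients of $A'$ and $A_0$ separately.

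The relation $\cL_k'$ is spanned by the transfers of $\cL(N_1^k)$ in each of the $\nu$ copies, together with the diagonal copy of $\cL(N^k)$. By Lemma~\ref{lem:cyclic}(4) and (L1), the logarithm of the torsion of the quotient of $A'$ is at most $mn(Cq^2k+O(1))+O_k(1)$.

For $A_0$, write $A_0\otimes\Q=\bigoplus_{j=0}^{2n}E^m_{(j)}$, numbering the levels along the chains. Let $F_j$ be $T^k$ for odd $j$ and $\Phi$ for even $j$. The relations are the integral points of
\[
(L_-)_{(0)},\qquad\{x_{(j-1)}-(F_jx)_{(j)}\mid x\in E^m\}\quad(1\le j\le2n),\qquad(L_+)_{(2n)} .
\]
Bases of these lattices form a square matrix. In the $j$th middle lattice, $x$ ranges over a subgroup of index $D(F_j)^m$ in the integral points of $E^m$. Factor out these indices, and use the middle columns to move $L_-$ from level $0$ to level $2n$. The absolute value of the determinant is then seen to be
\[
\big(D(T^k|E)\,D(\Phi)\big)^{mn}\;\big|\det(\Theta^n\mathbf b_-,\mathbf b_+)\big| ,
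\]
where $\mathbf b_\pm$ are integral bases of $L_\pm$. Since $\Theta$ preserves $L_-$ with determinant one, the last factor equals $|\det(\mathbf b_-,\mathbf b_+)|$. It is nonzero and \emph{independent of $n$}. In particular the quotient of $A_0$ is finite, which proves the first assertion. Finally, $\log D(T^k|E)\le\nu k\log q+O(1)$ by Lemma~\ref{lem:cyclic}(2), and $\log D(\Phi)=O(1)$.
\end{proof}

\begin{lemma}\label{lem:upper}
Both $b_1(Y_n)$ and $\log r(Y_n)$ are at most
\[mn\big(Cq^2k\log q+O(1)\big)+O_k(1).\]
\end{lemma}

\begin{proof}
Call a rational cochain $(z_1,\dots,z_\nu)$ on $B_k$ \emph{passive} if $z_i=\pi^*y_i+z$. Here $\pi\colon N^k\to N_1^k$ is the covering map, the $y_i$ are cochains on $N_1^k$, and $z$ is a cochain on $N^k$ which does not depend on $i$. The passive cochains form a subcomplex. It has a complementary subcomplex, in which the $z_i$ have zero invariant part and zero sum. By Lemma~\ref{lem:cyclic}(1), the first cohomology of this complement is dual to the copy of $E$ on the inputs.

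By Lemma~\ref{lem:tor}, every class in $H^1(Y_n;\Q)$ vanishes on all copies of $E$. The copies of $B_k$ in $Y_n$ are disjoint. So every class is represented by a cocycle which is passive on each of them.

Let $J\colon\ZZ^d\to C^1(Y_n;\ZZ)$ parametrize such cochains, by the values of the $y_i$ and $z$ for each copy of $B_k$ and by the values on all remaining edges. Then
\[
d\le mn\big(Cq^2k+O(1)\big)+O_k(1),\qquad\|J\|\le2q,\qquad\|\delta J\|\le Cq,
\]
where $\delta$ is the coboundary. The lattice $\ker(\delta J)$ maps onto a finite index subgroup of $H^1(Y_n;\ZZ)$. Thus $b_1(Y_n)\le d$. Applying (L2) first to $\delta J$ and then to this map, we get $\covol\ker(\delta J)\le(Cq)^d$ and $r(Y_n)\le(Cq^2)^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Fix $0<\eta<1$. For a finite cover $Y$ of $X_1$, put
\[
c(Y)=\log|\Tor H_1(Y;\ZZ)|+b_1(Y)+\big(\log r(Y)+\eta\,v(Y)+b_1(Y)\log(2/\eta)\big).
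\]
This quantity is additive over components, and by Lemma~\ref{lem:reg} each of its three terms is nonnegative. By~\eqref{eq:size} and Lemmas~\ref{lem:tor} and~\ref{lem:upper},
\[
\frac{c(Y_n)}{v(Y_n)}\le\eta+\big(3+\log(2/\eta)\big)\Big(\frac{C\log q}{q}+\frac{O(1)}k+\frac{O_k(1)}n\Big).
\]
Choose $q$, then $k$, then $n$, so that the right side is at most $2\eta$. Some component $Y$ of $Y_n$ then has $c(Y)\le2\eta\,v(Y)$. For this component, $\log|\Tor H_1(Y;\ZZ)|$ and $b_1(Y)$ are at most $2\eta\,v(Y)$, and
\[
|\log r(Y)|\le2\eta\big(1+\log(2/\eta)\big)v(Y).
\]
The ratio $v(Y)/\vol(Y)$ depends only on $X_1$ and its triangulation. In view of~\eqref{eq:compare}, the theorem follows on taking $\eta$ small.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Put $M_0=M$. Given $M_{j-1}$, residual finiteness provides a finite cover of it with injectivity radius greater than $j$. Apply Theorem~\ref{thm:small} to this cover with $\epsilon=1/j$, and call the result $M_j$. The first two limits vanish by construction. Since $\vol(M_j)\to\infty$, the third vanishes by~\eqref{eq:CM}.
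\end{proof}

\end{document}
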